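\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{corollary}[defn]{Corollary}
\newtheorem{maintheorem}{Theorem}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\mone}{\langle-1\rangle}
\newcommand{\pone}{\langle1\rangle}

\begin{document}

\title{Interpolation of definite cobordisms and a converse to Donaldson's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homology cobordism group, preordered by cobordisms with
standard negative-definite form, has the Riesz interpolation property. An
analogous statement holds for cobordisms with prescribed intersection forms.
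The same construction shows that, up to diagonal summands, Donaldson's theorem
is the only restriction on which finite families of positive- and
negative-definite lattices can be bounded by a single rational homology sphere.
As an application we show that distinct homomorphisms of Fr{\o}yshov type are
always jointly surjective.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The definite intersection forms of smooth four-manifolds with a given boundary
are constrained in two ways. When there are fillings of both signs, Donaldson's
theorem \cite{don} applies to their union. A single filling is subject to the
inequalities of Fr{\o}yshov \cite{f1} and of Ozsv\'ath and Szab\'o \cite{os}; the
latter is made effective by the lattice theorems of Elkies \cite{elkies} and of
Owens and Strle \cite{ows}. Such tools have been used to classify the definite
fillings of particular manifolds \cite{sca,gs,amp}, and to find manifolds which
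have none \cite{nst,gl}. Here we ask a question in the opposite direction: when
can several fillings, or several cobordisms, be made to share one boundary?

Let $Y$ and $Y'$ be integral homology three-spheres and let $R$ be a unimodular
lattice. Write $Y\xrightarrow{R}Y'$ if there is a smooth cobordism $W$ from $Y$
to $Y'$, with $H_1(W;\zz)=0$, whose intersection form agrees with $R$ after
copies of $\mone$ are added to each. Write $Y\preceq Y'$ if this holds with
$R=0$. Thus $S^3\preceq Y$ means that $Y$ bounds a four-manifold with trivial
first homology and standard negative-definite form. The relation $\preceq$ is a
translation-invariant preorder on the homology cobordism group $\Theta$; its
analogue for knots was studied by Cochran, Harvey and Horn \cite{chh}, following
Cochran and Gompf \cite{cg}. Our main result is as follows.

\begin{maintheorem}
\label{thm:main}
Let $A_1,\dots,A_r$ and $B_1,\dots,B_s$ be homology spheres, and let
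$R_1,\dots,R_r$ and $R'_1,\dots,R'_s$ be unimodular lattices. There is a homology
sphere $C$ with
$$A_i\xrightarrow{\ R_i\ }C\xrightarrow{\ R'_j\ }B_j\qquad\mbox{for all $i,j$}$$
if and only if $A_i\xrightarrow{R_i\oplus R'_j}B_j$ for all $i,j$.

In particular, if $A_i\preceq B_j$ for all $i,j$, then there is a homology sphere
$C$ with $A_i\preceq C\preceq B_j$ for all $i,j$.
\end{maintheorem}

The last statement is the Riesz interpolation property \cite{goodearl}. Other
choices of lattices show that the least value of $b_2^+$ of a cobordism defines a
distance on $\Theta$ whose balls have the Helly property
(Corollary \ref{cor:riesz}). The closest earlier result we know is the theorem of
Freedman and Taylor \cite{ft}, which splits one simply-connected four-manifold
along a homology sphere according to a splitting of its form. The point of
Theorem \ref{thm:main} is that one homology sphere serves for all $rs$ pairs.

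The idea of the proof is to embed fillings of all the $A_i$ in a single filling
of $B_j$, allowing them to intersect. We then arrange that a thickening of their
union is independent of $j$, and take $C$ to be its boundary. This construction
is given in Section \ref{sec:plumb}, and the theorem is proved in Section
\ref{sec:proof}. It uses no gauge theory. The ingredients are theorems of Wall
and Gompf, Casson's finger moves \cite{casson}, and the removal of double points
by blowing up, as in \cite{cg}.

In Section \ref{sec:converse} we apply the construction to nonunimodular forms.
Fix a finite abelian group $G$ with a nonsingular symmetric $\qq/\zz$-valued
pairing. A \emph{marking} of a lattice $\Lambda$ is an isomorphism of
$\Lambda^*/\Lambda$ with $G$ which respects the pairings. Two marked lattices may
be glued to give a unimodular lattice
$$\Lambda\cup\Lambda'=\{(x,y)\in\Lambda^*\oplus\Lambda'^*\ |\ [x]=[y]\in G\},
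\qquad (x,y)^2=x^2-y^2.$$
Suppose $Y$ is a rational homology sphere with $H_1(Y;\zz)$ identified with $G$,
so that the pairing is minus the linking form. The form of any filling $X$ with
$H_1(X;\zz)=0$ is then marked. We say that $Y$ \emph{stably bounds} a marked
definite lattice $\Lambda$ if it has such a filling whose marked form is the sum
of $\Lambda$ and a diagonal unimodular lattice of the same sign.

\begin{maintheorem}
\label{thm:converse}
Let $\Lambda_1,\dots,\Lambda_r$ be negative-definite lattices and
$\Lambda'_1,\dots,\Lambda'_s$ positive-definite lattices, all marked by $G$, with
$r,s\ge1$. There is a rational homology sphere which stably bounds all of them if
and only if each $\Lambda_i\cup\Lambda'_j$ is diagonalisable.
\end{maintheorem}

Necessity is Donaldson's theorem; the new assertion is sufficiency.

As an application of Theorem \ref{thm:main} we consider the invariants which
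obstruct definite fillings. Call a nonzero homomorphism $f:\Theta\to\zz$ a
\emph{Fr{\o}yshov homomorphism} if it is monotone with respect to $\preceq$ and
takes a value at most $1$ on $-1$ surgery on every genus one knot in $S^3$. Half
the Heegaard Floer correction term $d$, with coefficients in any field, is an
example, by \cite[Theorem 9.6]{os} and \cite[Theorem 2.3]{ras}. So is the
instanton invariant $h$, by \cite{f1} and \cite[Corollary 1]{f2}. After a
geometric preliminary in Section \ref{sec:twist}, we prove the following in
Section \ref{sec:app}.

\begin{maintheorem}
\label{thm:froyshov}
Let $f_1,\dots,f_k$ be distinct Fr{\o}yshov homomorphisms.
\begin{enumerate}
\item[(a)] For any homology spheres $Y_1,\dots,Y_r$ there is a homology sphere $C$
with $Y_i\preceq C$ for all $i$ and $f_l(C)=\max_i f_l(Y_i)$ for all $l$.
\item[(b)] Every vector of nonnegative integers equals $(f_1(Y),\dots,f_k(Y))$ for
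some $Y\succeq S^3$. In particular $(f_1,\dots,f_k):\Theta\to\zz^k$ is onto.
\end{enumerate}
\end{maintheorem}

Thus the definite fillings of finitely many homology spheres can all be extended
to a common boundary, with no loss in either $d$ or $h$. Moreover two Fr{\o}yshov
homomorphisms either coincide or satisfy no relation at all.

These are existence theorems. The manifolds they produce are not explicit, the
number of blow-ups is not controlled, and they do not determine the fillings of a
preassigned three-manifold. We prove Theorem \ref{thm:main} for integral homology
spheres only.

\section{Plumbing a family of embeddings}
\label{sec:plumb}

All manifolds are smooth, compact and oriented, embeddings of codimension zero
preserve orientation, and homology has integer coefficients. A cobordism from $Y$
to $Y'$ is connected and has boundary $-Y\sqcup Y'$. A \emph{blow-up} of a
four-manifold is its connected sum with some copies of $\cpbar$. A
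\emph{2-handlebody} is obtained by attaching 2-handles to $B^4$. Lattices are
integral and nondegenerate, and $\mone^*$ denotes a sum of an unspecified number
of copies of $\mone$. We use freely that an odd indefinite unimodular lattice is
diagonalisable \cite{serre}, and hence determined by $b^+$ and $b^-$.

We need two classical theorems. The first combines the topological classification
of Freedman and Boyer \cite{freedman,boyer} with Gompf's theorem \cite{gompf} that
homeomorphic orientable four-manifolds are stably diffeomorphic. The hypothesis on
the signature serves only to make the diffeomorphism preserve orientation.

\begin{theorem}
\label{thm:stable}
Let $Z$ and $Z'$ be simply-connected four-manifolds bounded by the same homology
sphere, with isomorphic intersection forms of nonzero signature. Then
$Z\#k(S^2\times S^2)$ and $Z'\#k(S^2\times S^2)$ are orientation-preservingly
diffeomorphic for all large $k$.
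\end{theorem}

\begin{theorem}[Wall {\cite[Theorem 2]{wall}}]
\label{thm:wall}
Let $Z=Z'\#(S^2\times S^2)$, where $Z'$ is simply-connected with indefinite form,
and is either closed or bounded by a homology sphere. Then every automorphism of
the intersection form of $Z$ is induced by a diffeomorphism.
\end{theorem}

(The proof with homology sphere boundary is the same as in the closed case: Wall's
diffeomorphisms are supported in the interior, and his algebraic argument needs
only that the form is unimodular.)

We use Theorem \ref{thm:wall} as follows. Suppose $X\subset Z$ has unimodular
form, and $\phi:H_2(X)\to H_2(Z)$ preserves the forms. If the image of $\phi$ and
the image of the inclusion have isomorphic orthogonal complements, then the two
maps differ by an automorphism of $H_2(Z)$. Hence $\phi$ is also induced by an
embedding of $X$.

The next lemma will allow us to make several embeddings homologically independent.

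\begin{lemma}
\label{lem:indep}
Let $D_1,\dots,D_r$ be sublattices of a lattice $\Lambda^0$, each having an
orthogonal basis of vectors of square $\pm1$. Then there is a lattice
$\Lambda=\Lambda^0\oplus\mone^*$ with automorphisms $g_1,\dots,g_r$, acting
trivially on $\Lambda^*/\Lambda$, such that the sum map
$\bigoplus_i g_i(D_i)\to\Lambda$ is a split injection.
\end{lemma}

\begin{proof}
For each $i$ and each basis vector $x$ of $D_i$ we introduce new generators of
square $-1$, used for this pair $(i,x)$ only. If $x^2=1$, introduce $e,e',e''$ and
put $v=x+e+e'+e''$. If $x^2=-1$, introduce $e$ and put $v=x-e$. In both cases
$v^2=-2$, so the reflection $y\mapsto y+(y\cdot v)v$ is an automorphism of
$\Lambda$ which acts trivially on $\Lambda^*/\Lambda$. It sends $x$ to
$2x+e+e'+e''$ in the first case and to $e$ in the second.

For fixed $i$ the vectors $v$ are mutually orthogonal, and each is orthogonal to
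the other basis vectors of $D_i$. Let $g_i$ be the product of the corresponding
reflections. Then $e$ occurs with coefficient $1$ in $g_i(x)$, and does not occur
in the image of any other basis vector. These coefficients give a left inverse to
the sum map.
\end{proof}

\begin{proposition}
\label{prop:plumb}
Let $\Lambda$ be a lattice. Let $X_1,\dots,X_r$ be 2-handlebodies, with
form-preserving maps $\iota_i:H_2(X_i)\to\Lambda$ whose sum
$\bigoplus_iH_2(X_i)\to\Lambda$ is a split injection. Let $Z_1,\dots,Z_s$ be
simply-connected four-manifolds with unimodular forms, and let
$\psi_j:\Lambda\to H_2(Z_j)$ be form-preserving split injections. Suppose that for
all $i,j$ the map $\psi_j\iota_i$ is induced by an embedding of $X_i$ in the
interior of $Z_j$.

Then there is a four-manifold $N$ with connected boundary, $H_1(N)=0$ and
intersection form $\Lambda$, such that
\begin{enumerate}
\item[(a)] each $\iota_i$ is induced by an embedding of $X_i$ in the interior of $N$;
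\item[(b)] each $\psi_j$ is induced by an embedding of $N$ in the interior of a
blow-up of $Z_j$, whose complement has trivial first homology and intersection
form $\psi_j(\Lambda)^\perp\oplus\mone^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that each $X_i$ has at least one 2-handle. We build $N$ in three
steps.

\emph{Step 1: a common plumbing.} The 2-handles of the $X_i$ determine part of a
basis of $\Lambda$; complete it by classes $z_1,\dots,z_t$. In each $Z_j$
represent the classes $\psi_j(z_l)$ by generically immersed spheres. Isotope each
$X_i\subset Z_j$ so that its 0-handle is a small ball, disjoint from the spheres
and from the other handlebodies, and its 2-handles are thin neighbourhoods of
their cores. We refer to the cores and the spheres as \emph{sheets}. We may assume
that they meet only in transverse interior double points. The cores of a single
$X_i$ remain disjoint and embedded.

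Consider two distinct sheets which are not cores of the same $X_i$. Their
algebraic intersection number is the product of the corresponding classes in
$\Lambda$, and so does not depend on $j$. A finger move adds one positive and one
negative intersection between them, and can be chosen to miss all other sheets.
On a core it is realised by an isotopy of the relevant $X_i$. We may also add a
local double point of either sign to a sphere, without changing its class. After
such moves the numbers of positive and of negative double points, for each pair
of sheets and for each sphere with itself, are independent of $j$. We may also
assume that the union of the sheets and 0-handles is connected.

A regular neighbourhood of this union is obtained from the $X_i$ and from disc
bundles over $S^2$ by plumbing at the double points. The Euler number of the
bundle for $z_l$ is $z_l^2$ minus twice the signed number of double points of the
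sphere. The neighbourhood is therefore a manifold $N_0$ which does not depend on
$j$. It contains each $X_i$ and has a handle decomposition with handles of index
at most $2$. Moreover $H_1(N_0)$ is free, $H_2(N_0)=\Lambda$, and the embedding in
$Z_j$ induces $\psi_j$.

\emph{Step 2: curves which are trivial in every complement.} Let $E_j$ be the
closure of $Z_j\setminus N_0$; it is connected. By excision and duality,
$H_2(Z_j,E_j)\cong H^2(N_0)=\Lambda^*$, so there is an exact sequence
\begin{equation}
\label{eqn:comp}
H_2(Z_j)\longrightarrow\Lambda^*\longrightarrow H_1(E_j)\longrightarrow0.
\end{equation}
The first map is the adjoint of $\psi_j$. It is onto, since $\psi_j$ is split and
$H_2(Z_j)$ is unimodular. Hence $G_j=\pi_1(E_j)$, based at a fixed point of
$\partial N_0$, is a finitely generated perfect group.

Choose finitely many generators for each $G_j$. For every generator $g$ of $G_j$,
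attach a 1-handle to $N_0$ near the base point. Embed this handle in $E_j$ along a
loop representing $g$, and in each $E_{j'}$ with $j'\ne j$ along a trivial loop.
The result is a manifold $N_1$ which is embedded in every $Z_j$. Its complement
$E_j'$ still has fundamental group $G_j$, since only neighbourhoods of arcs have
been removed. By construction the homomorphism
$$\pi_1(\partial N_1)\longrightarrow G_1\times\dots\times G_s$$
is onto. The target is perfect, so the commutator subgroup of
$\pi_1(\partial N_1)$ already maps onto it. It follows that every class in
$H_1(\partial N_1)$ is represented by an element of the kernel.

Now $H_1(N_1)$ is free and $H_1(\partial N_1)\to H_1(N_1)$ is onto. We may
therefore choose disjoint knots $\gamma_1,\dots,\gamma_m\subset\partial N_1$ which
form a basis of $H_1(N_1)$ and are null-homotopic in every $E_j'$.

\emph{Step 3: common 2-handles.} In each $E_j'$ the knots $\gamma_l$ bound
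generically immersed discs. Near a double point of either sign there are complex
coordinates, compatible with the orientation of $Z_j$, in which the two unoriented
branches are the axes. Blowing up all the double points thus gives disjoint
embedded discs. Each disc determines a framing of its boundary, and blowing up a
further point of the disc lowers this framing by one. So we may arrange that the
framing of each $\gamma_l$ is independent of $j$.

Let $N$ be the result of attaching 2-handles to $N_1$ along these framed knots. It
embeds in a blow-up of each $Z_j$. Since the $\gamma_l$ form a basis of
$H_1(N_1)$, we have $H_1(N)=0$ and $H_2(N)=H_2(N_1)=\Lambda$. The blow-ups took
place away from $N_1$, so the embedding induces $\psi_j$. The boundary of $N$ is
connected because $N$ is connected and has no handles of index greater than $2$.

Finally, the sequence (\ref{eqn:comp}) for $N$ shows that its complement has
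trivial first homology. As $H^1(N)=0$, the preceding terms of the same sequence
identify the second homology of the complement with the orthogonal complement of
$\Lambda$ in the blown-up manifold.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

The relations $\xrightarrow{R}$ depend only on homology cobordism classes. We use
this to control fundamental groups. Say that a cobordism is \emph{generated by its
incoming end} if the fundamental group of that end maps onto the fundamental group
of the cobordism. This holds if there are no 1-handles. It is preserved by
composition, and by connected sum along an arc with a product cobordism.

\begin{lemma}
\label{lem:pi1}
Let $W_j$ be a cobordism from $A$ to $B_j$ with $H_1(W_j)=0$, for $1\le j\le s$,
where $A$ and the $B_j$ are homology spheres. Then there is a homology sphere $A'$,
homology cobordant to $A$, such that for each $j$ there is a cobordism from $A'$
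to $B_j$ which is generated by its incoming end and has the same form as $W_j$.
\end{lemma}

\begin{proof}
Decompose $W_j$ relative to $A$ into handles of index $1$, $2$ and $3$. Since
$H_1(W_j,A)=0$, after handle slides some of the 2-handles cancel the 1-handles
algebraically. Together with the 1-handles they form a homology cobordism from $A$
to a homology sphere $A^{(j)}$. The remaining handles form a cobordism $V_j$ from
$A^{(j)}$ to $B_j$, with no 1-handles and with the same form as $W_j$.

Read backwards, with its orientation reversed, the first piece is a homology
cobordism from $A^{(j)}$ to $A$ with no 1-handles. Also, removing a ball from
$(A\setminus B^3)\times I$ gives a homology cobordism from $A\#{-A}$ to $S^3$ which
is generated by its incoming end. Let $A'$ be the connected sum of
$A^{(1)},\dots,A^{(s)}$ and $s-1$ copies of $-A$. For fixed $j$, convert each
$A^{(l)}$ with $l\ne j$ to $A$ and cancel it against a copy of $-A$. This gives a
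homology cobordism from $A'$ to $A^{(j)}$ which is generated by its incoming end.
Composing it with $V_j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $C$ exists, the required cobordisms from $A_i$ to $B_j$ are obtained by
composition. For the converse, choose cobordisms $W_{ij}$ from $A_i$ to $B_j$ with
trivial first homology and form $R_i\oplus R_j'\oplus\mone^*$. By Lemma
\ref{lem:pi1} we may assume that each is generated by its incoming end.

Choose a 2-handlebody $X_i$ with boundary $A_i$. Summing with copies of $\cp$ and
$\cpbar$, we arrange that its form is odd and indefinite, and that
$b^+(X_i)+b^+(R_i)$ is independent of $i$. Then
$$Z_{ij}=X_i\cup_{A_i}W_{ij}$$
is simply-connected, has boundary $B_j$, and has an odd indefinite form whose $b^+$
does not depend on $i$. Blow up the $W_{ij}$ so that $b^-(Z_{ij})$ is also
independent of $i$, and exceeds $b^+(Z_{ij})$. By Theorem \ref{thm:stable} there is
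a $k\ge1$ such that, for all $i$ and $j$,
$$Z_{ij}\#k(S^2\times S^2)\cong Z_j:=Z_{1j}\#k(S^2\times S^2).$$
Perform these connected sums inside $X_i$, and continue to write $X_i$ for the
result. It is still a 2-handlebody with boundary $A_i$, and
$b^+(X_i)+b^+(R_i)$ is still independent of $i$. Now every $X_i$ is embedded in
every $Z_j$, with orthogonal complement $R_i\oplus R_j'\oplus\mone^*$.

The lattices $H_2(X_i)\oplus R_i$ are odd and indefinite with the same $b^+$. After
adding suitable numbers of copies of $\mone$ they are all isomorphic to one lattice
$\Lambda^0$. Apply Lemma \ref{lem:indep} to the diagonalisable sublattices
$H_2(X_i)\subset\Lambda^0$. We obtain a unimodular lattice $\Lambda$ and
form-preserving maps $\iota_i:H_2(X_i)\to\Lambda$, whose sum is a split injection,
such that the image of $\iota_i$ has orthogonal complement $R_i\oplus\mone^*$.

We have $b^+(Z_j)=b^+(\Lambda)+b^+(R_j')$. So after blowing up $Z_j$ sufficiently
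often there is an isomorphism
$$H_2(Z_j)\cong\Lambda\oplus R_j'\oplus\mone^*.$$
Let $\psi_j$ be the inclusion of the first summand. The image of $\psi_j\iota_i$
and the image of our embedding of $X_i$ both have orthogonal complement
$R_i\oplus R_j'\oplus\mone^*$, necessarily of the same rank. By Theorem
\ref{thm:wall}, the map $\psi_j\iota_i$ is induced by an embedding.

Let $N$ be given by Proposition \ref{prop:plumb} and put $C=\partial N$. This is a
homology sphere, since $H_1(N)=0$ and $\Lambda$ is unimodular. The complement of
$X_i$ in $N$ is a cobordism from $A_i$ to $C$. By the Mayer--Vietoris sequence it
has trivial first homology and form $R_i\oplus\mone^*$. The complement of $N$ in
the blow-up of $Z_j$ is a cobordism from $C$ to $B_j$, with trivial first homology
and form $R_j'\oplus\mone^*$.
\end{proof}

Let $\beta(Y,Y')$ be the least $p\ge0$ such that $Y\xrightarrow{\pone^p}Y'$. Then
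$\beta(Y,Y')=0$ means $Y\preceq Y'$. For $p\ge1$, we have $\beta(Y,Y')\le p$ exactly
when there is a cobordism with trivial first homology and $b_2^+\le p$. Lower bounds
for this quantity come from instanton homology \cite{dlm}. The function
$\rho(Y,Y')=\max\{\beta(Y,Y'),\beta(Y',Y)\}$ is a pseudometric on $\Theta$. From now
on we often write $\Theta$ additively, with $0=[S^3]$.

\begin{corollary}
\label{cor:riesz}
\begin{enumerate}
\item[(a)] If $0\preceq x\preceq a_1+\dots+a_n$ in $\Theta$, with each
$a_t\succeq0$, then $x=x_1+\dots+x_n$ with $0\preceq x_t\preceq a_t$.
\item[(b)] Suppose that $\beta(A_i,B_j)\le p_i+q_j$ for all $i\le r$ and $j\le s$,
where $p_i,q_j$ are nonnegative integers. Then there is a homology sphere $C$ with
$\beta(A_i,C)\le p_i$ and $\beta(C,B_j)\le q_j$ for all $i,j$.
\item[(c)] Finitely many closed $\rho$-balls which meet pairwise have a common point.
\end{enumerate}
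\end{corollary}

\begin{proof}
Part (a) is the usual consequence of interpolation \cite{goodearl}. Put
$b=a_2+\dots+a_n$. Each of $0$ and $x-b$ precedes each of $x$ and $a_1$, so some
$x_1$ lies between the two pairs. Then $0\preceq x_1\preceq a_1$ and
$0\preceq x-x_1\preceq b$, and we use induction. Part (b) is Theorem \ref{thm:main}
with $R_i=\pone^{p_i}$ and $R_j'=\pone^{q_j}$. For (c), we may assume the radii are
integers; take $A_i=B_i$ to be the centres and $p_i=q_i$ the radii.
\end{proof}

\section{Proof of Theorem \ref{thm:converse}}
\label{sec:converse}

We need the stable equivalence of lattices with isomorphic linking pairings, which
goes back to Kneser and Puppe \cite{kp}. We include a proof in order to keep track of
the markings.

\begin{lemma}
\label{lem:marked}
If $\Lambda_1$ and $\Lambda_2$ are marked by $G$, there are unimodular lattices
$U_1,U_2$ and an isomorphism of marked lattices
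$\Lambda_1\oplus U_1\cong\Lambda_2\oplus U_2$.
\end{lemma}

\begin{proof}
Let $U_2=\Lambda_1\cup\Lambda_2$ and $M=\Lambda_2\oplus U_2$. As $\Lambda_1^*$ is
free, there is a homomorphism $f:\Lambda_1^*\to\Lambda_2^*$ with $[f(x)]=[x]$ in $G$.
The map
$$\phi(x)=\big(f(x),\,(x,f(x))\big)$$
preserves the forms and the markings. It sends $\Lambda_1^*$ into $M^*$ and
$\Lambda_1$ into $M$. Each element of $M$ pairs integrally with $\phi(\Lambda_1^*)$,
so its orthogonal projection to the span of $\phi(\Lambda_1)$ lies in
$\phi(\Lambda_1)$. Thus $\phi(\Lambda_1)$ is an orthogonal summand of $M$. Comparing
determinants shows that its complement is unimodular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Suppose that $Y$ stably bounds $\Lambda_i$ and $\Lambda_j'$, with fillings $X$ and
$X'$. Then $X\cup_Y-X'$ is a closed manifold with negative-definite form
$(\Lambda_i\cup\Lambda_j')\oplus\mone^*$. By Donaldson's theorem this form is
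diagonalisable, and hence so is $\Lambda_i\cup\Lambda_j'$.

Conversely, suppose that all the glued lattices are diagonalisable. By repeated use
of Lemma \ref{lem:marked} there is a marked lattice $\Lambda^0$ which, for every $i$,
is isomorphic to the sum of $\Lambda_i$ and a unimodular lattice. Adding
$\pone^2\oplus\mone^2$ makes these unimodular lattices odd and indefinite, so that
$$\Lambda^0\cong\Lambda_i\oplus\pone^b\oplus\mone^*,\qquad b=b^+(\Lambda^0)\ge2.$$
Apply Lemma \ref{lem:indep} to the $r$ sublattices $\pone^b$ so obtained. This gives a
marked lattice $\Lambda$ and maps $\iota_i:\pone^b\to\Lambda$ whose sum is a split
injection. The orthogonal complement of the image of $\iota_i$ is
$\Lambda_i\oplus\mone^*$ as a marked lattice. Let $X_i$ be $\#b\,\cp$ with a ball
removed, and identify its form with $\pone^b$.

The lattice $\Lambda\cup\Lambda_j'$ is odd and unimodular, with $b^+=b\ge2$ and
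$b^-\ge2$. Identify it with the form of a closed manifold
$$Z_j=\#b\,\cp\ \#\,c_j\cpbar,$$
and let $\psi_j$ be the inclusion of $\Lambda$. This is a split injection with
orthogonal complement $-\Lambda_j'$. Since $b,c_j\ge2$, the manifold $Z_j$ splits off
$S^2\times S^2$ as required in Theorem \ref{thm:wall}. The orthogonal complement of
the image of $\psi_j\iota_i$ is $(\Lambda_i\cup\Lambda_j')\oplus\mone^*$, which by
hypothesis is $\mone^{c_j}$. This is also the complement of the standard copy of $X_i$
in $Z_j$. Hence $\psi_j\iota_i$ is induced by an embedding.

Let $N$ be given by Proposition \ref{prop:plumb} and put $Y=\partial N$. Then $Y$ is a
rational homology sphere with $H_1(Y)=\Lambda^*/\Lambda=G$. Replacing $X_i\subset N$
by a ball gives a filling of $Y$ with trivial first homology and marked form
$\Lambda_i\oplus\mone^*$. The complement of $N$ in the blow-up of $Z_j$, with its
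orientation reversed, is a filling of $Y$ with trivial first homology and form
$\Lambda_j'\oplus\pone^a$ for some $a$. Its marking is the given one, because it is
determined by the way $\Lambda$ and $\Lambda'_j$ are glued in $H_2(Z_j)$.
\end{proof}

\section{Surgeries on double twist knots}
\label{sec:twist}

For $m\ge1$ let $K_m$ be the boundary of the standard genus one surface in $S^3$, made
of a disc and two interlaced unknotted bands, in which both bands have framing $m$.
Thus $K_1$ is the left-handed trefoil. Write $Y_{\pm1}(\gamma)$ for $\pm1$ surgery on a
knot $\gamma$ in a homology sphere $Y$, and put $\Sigma_m=S^3_{-1}(K_m)$. The trace of
the surgery shows that $\Sigma_m\succeq0$. In this section we show that the sums of
these manifolds are cofinal in $\Theta$.

Call a cobordism between homology spheres \emph{standard} if it is simply-connected and
has form $\mone^*$. The next lemma is a version of the satellite argument used in
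\cite{chh}.

\begin{lemma}
\label{lem:local}
Let $W$ be a standard cobordism from $Y$ to $T$, and let $\gamma\subset Y$ be a knot
bounding a surface $F$ of genus $g\ge1$. Then for all large $m$ there is a standard
cobordism from $Y_{-1}(\gamma)$ to $T\#S^3_{-1}(\#^gK_m)$.
\end{lemma}

\begin{proof}
A closed neighbourhood $H$ of $F$ is a handlebody, consisting of a ball $B$ and $2g$
one-handles which thicken the bands of $F$. Embed a second copy of $H$ in a ball in $T$,
so that $F$ becomes a boundary sum of $g$ standard genus one surfaces. The framings of
its bands will be chosen below. Join the two copies of $B$ by an embedded $B\times I$ in
$W$. The complement of $B\times I$ is simply-connected.

For each one-handle of $H$, its cores in $Y$ and in $T$ together with two arcs in
$\partial B\times I$ form a framed circle in the boundary of this complement. These
circles are disjoint and bound generically immersed discs. Blow up all the double points
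to obtain disjoint embedded discs. For each disc there is exactly one framing of the
corresponding band in $T$ for which the framing of the circle extends over the disc.
Blowing up a further point of the disc increases this framing by one. For any large $m$
we may therefore make all these framings equal to $m$, using at least one such further
blow-up on each disc.

We obtain a blow-up $W''$ of $W$ containing an embedded $H\times I$, which is the given
copy of $H$ in $Y$ and which carries $\gamma$ to a local copy of $\#^gK_m$ in $T$. Let $E$
be the closure of its complement. The group $\pi_1(E)$ is normally generated by the
meridians of the $2g$ discs. Each of these bounds a punctured exceptional sphere in $E$,
so $E$ is simply-connected.

Let $H'$ be the result of $-1$ surgery on $\gamma\subset H$, and set
$W'=E\cup(H'\times I)$. This is a cobordism from $Y_{-1}(\gamma)$ to
$T\#S^3_{-1}(\#^gK_m)$. The knot $\gamma$ is isotopic to a curve in $\partial H$ whose
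surface framing is the framing given by $F$. The surgery thus amounts to a Dehn twist of
$\partial H$, and $H'$ is again a handlebody. Hence $\pi_1(\partial H')$ maps onto
$\pi_1(H')$, and $W'$ is simply-connected.

It remains to find the form of $W'$. Because of $F\times I$, the annulus $\gamma\times I$
is trivial in $H_2(W'',\partial W'')$. So, after tubing, every class in $H_2(W'')$ is
represented by a surface disjoint from this annulus. These surfaces persist in $W'$, whose
form therefore contains a copy of the unimodular form of $W''$. The two cobordisms have the
same Euler characteristic and hence the same $b_2$, so their forms are isomorphic.
\end{proof}

\begin{proposition}
\label{prop:cofinal}
For every $x\in\Theta$ there is an $n\ge0$ such that $x\preceq n\Sigma_m$ for all large $m$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the class of homology spheres which admit a standard cobordism to a
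connected sum, possibly empty, of $-1$ surgeries on knots in $S^3$ bounding genus one
surfaces. We show that every homology sphere lies in $\mathcal T$.

The class $\mathcal T$ contains $S^3$ and is closed under connected sum. It is also closed
under $+1$ surgery on any knot. Indeed there is a 2-handle cobordism with form $\mone$ from
$Y_{+1}(\gamma)$ to $Y$, whose fundamental group is generated by that of $Y$, and its
composite with a standard cobordism is standard. By Lemma \ref{lem:local}, $\mathcal T$ is
closed under $-1$ surgery on knots bounding genus one surfaces.

Suppose that $K,K'\subset S^3$ differ by a crossing change. Then $S^3_{-1}(K)$ is obtained
from $S^3_{-1}(K')$ by $\pm1$ surgery on a crossing circle which has linking number zero
with $K'$. This circle bounds a genus one surface in the exterior of $K'$, obtained by
tubing the crossing disc along $K'$. By induction on the unknotting number,
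$S^3_{-1}(K)\in\mathcal T$ for every knot $K$.

Now let $Y\in\mathcal T$ and let $\gamma\subset Y$ be any knot. Lemma \ref{lem:local} gives
a standard cobordism from $Y_{-1}(\gamma)$ to a connected sum of $-1$ surgeries on knots in
$S^3$. We have just shown that this sum lies in $\mathcal T$, so $Y_{-1}(\gamma)$ does too.
Every homology sphere is obtained from $S^3$ by a sequence of $\pm1$ surgeries on knots, and
so lies in $\mathcal T$.

Finally, if $K\subset S^3$ bounds a genus one surface, then Lemma \ref{lem:local} with
$W=S^3\times I$ gives $S^3_{-1}(K)\preceq\Sigma_m$ for all large $m$.
\end{proof}

\section{Application: Fr{\o}yshov homomorphisms}
\label{sec:app}

Let $f$ be a Fr{\o}yshov homomorphism. Then $f(\Sigma_m)\in\{0,1\}$ for every $m$. As $f$ is
nonzero, it is positive on some element of $\Theta$, and Proposition \ref{prop:cofinal}
implies that $f(\Sigma_m)=1$ for all large $m$.

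\begin{lemma}
\label{lem:directed}
If $f(x)\le0$, then there is a $z\in\Theta$ with $z\succeq x$, $z\succeq0$ and $f(z)=0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:cofinal} we may choose $n\ge1$ and $\sigma=\Sigma_m$ with
$f(\sigma)=1$ and $\pm x\preceq n\sigma$. Then $0\preceq x+n\sigma\preceq2n\sigma$, so
Corollary \ref{cor:riesz}(a) gives
$$x+n\sigma=y_1+\dots+y_{2n},\qquad0\preceq y_t\preceq\sigma.$$
Each $f(y_t)$ is $0$ or $1$, and the value $1$ occurs exactly $f(x)+n\le n$ times. Let $z$ be
the sum of those $y_t$ with $f(y_t)=0$. Then $z\succeq0$ and $f(z)=0$. Bounding each of the
other terms by $\sigma$ gives $x+n\sigma\preceq z+n\sigma$, and hence $x\preceq z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:froyshov}]
(a) First fix $l$, and suppose that $f_l(Y_2)\le f_l(Y_1)$. Apply Lemma \ref{lem:directed} to
$x=Y_2-Y_1$. Then $Y_1+z$ is an upper bound for $Y_1$ and $Y_2$ on which $f_l$ takes the value
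$f_l(Y_1)$. By induction on $r$, the $Y_i$ have an upper bound $C_l$ with
$f_l(C_l)=\max_if_l(Y_i)$. Theorem \ref{thm:main} now provides a $C$ with
$Y_i\preceq C\preceq C_l$ for all $i$ and $l$. By monotonicity, $f_l(C)=\max_if_l(Y_i)$ for
every $l$.

(b) Choose $\sigma=\Sigma_m$ on which all the $f_l$ equal $1$, and fix $l$. For each $l'\ne l$
there is an element of $\Theta$ on which $f_l$ and $f_{l'}$ differ. Subtracting a multiple of
$\sigma$, and changing sign if necessary, gives an element $x_{l'}$ with $f_{l'}(x_{l'})=0$ and
$f_l(x_{l'})\ge1$.

Applying (a) to the negatives of $\sigma$ and the $x_{l'}$, we find a lower bound $w$ for these
elements on which each of $f_1,\dots,f_k$ attains the minimum of its values on them. Thus
$f_l(w)=1$, and $f_{l'}(w)\le0$ for $l'\ne l$. Applying (a) to $w$ and $0$ then gives
$u_l\succeq0$ with $f_l(u_l)=1$ and $f_{l'}(u_l)=0$ for $l'\ne l$. Sums of the $u_l$ realise
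every vector of nonnegative integers.
\end{proof}

We end with a uniqueness statement. It reduces the comparison of two invariants to manifolds
which bound the standard definite form.

\begin{corollary}
\label{cor:unique}
Let $f$ be a Fr{\o}yshov homomorphism and let $g:\Theta\to\rr$ be a monotone homomorphism. If
$g(Y)=0$ whenever $Y\succeq S^3$ and $f(Y)=0$, then $g$ is a multiple of $f$.
\end{corollary}

\begin{proof}
If $f(x)=0$, then Lemma \ref{lem:directed} gives $g(x)\le g(z)=0$. The same holds for $-x$, so
$g$ vanishes on the kernel of $f$.
\end{proof}

\end{document}
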